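\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[matrix,arrow]{xy}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand\sO{\mathcal{O}}
\newcommand\sB{\mathcal{B}}
\newcommand\sG{\mathcal{G}}
\newcommand\sH{\mathcal{H}}
\newcommand\sEnd{\mathcal{E}nd}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Ga{\mathbb{G}_a}
\newcommand\Gm{\mathbb{G}_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}

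\begin{document}

\title[Functorial \'etalification]{Functorial \'etalification in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an \'etalification algorithm for proper Deligne--Mumford morphisms over
an arbitrary noetherian base, in any characteristic, that commutes with flat
base change. It uses blow-ups, root stacks and Artin--Schreier stacks, and in
characteristic zero the first two suffice. The main step is a functorial
factorization theorem for proper birational morphisms with finite diagonal.
\end{abstract}

\maketitle

\section*{Introduction}

Blow-ups can make a morphism flat~\cite{RG}, but they do not remove
ramification. To make a generically \'etale morphism \'etale without changing it
generically, one has to give the base stabilizers. Rydh showed that blow-ups and
root stacks suffice for tame ramification~\cite{Ryd-tame}, and he treated wild
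ramification in characteristic $p$ with Artin--Schreier stacks,
see~\cite{Ryd-wild} and the introduction of~\cite{Ryd-flat}. These procedures
involve many choices.

In~\cite{Ryd-flat}, Rydh proves that proper morphisms have a \emph{functorial}
flatification. From this, resolution of singularities, Abhyankar's lemma and
purity, he deduces functorial \'etalification over a base that is smooth over a
field of characteristic zero. He then asks whether there is a functorial
algorithm over singular bases, and whether there is one in positive
characteristic. We give a single algorithm that covers both cases, as well as
mixed characteristic.

By a \emph{stacky blow-up sequence} we mean a finite sequence of blow-ups, root
stacks and Artin--Schreier stacks. The last are explicit flat birational
morphisms with additive stabilizers, defined in Section~\ref{S:AS}. The basic
example in characteristic $p$ is the stack quotient of the cover
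$w^p-s^{p-1}w=a$ by the action $w\mapsto w+s$ of $\ZZ/p\ZZ$.

\begin{theoremalpha}[Functorial \'etalification]\label{T:A}
Let $f\colon X\to S$ be a proper morphism with finite diagonal between
noetherian algebraic stacks, and let $U\subseteq S$ be the maximal open substack
over which $f$ is \'etale. Assume that $f$ is Deligne--Mumford or that $f|_U$ is
representable. Then there is a commutative square
\[
\xymatrix{
\widetilde{X}\ar[d]_{\widetilde{f}}\ar[r]^{h} & X\ar[d]^{f}\\
\widetilde{S}\ar[r]^{g} & S
}
\]
in which $\widetilde{f}$ is \'etale and $g$ and $h$ are stacky blow-up sequences
with centers over $S\smallsetminus U$. Both sequences are functorial for flat
morphisms $S'\to S$ of noetherian stacks. Furthermore:
\begin{enumerate}
\item In characteristic zero, only blow-ups and root stacks occur.
\item If $f$ is Deligne--Mumford, then so are the morphisms $g$ and $h$.
\end{enumerate}
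\end{theoremalpha}

The base need not be reduced, excellent or defined over a field. If both
alternatives in the hypothesis on $f$ are dropped, then the theorem fails, even
without functoriality (Example~\ref{E:counter}).

We deduce Theorem~\ref{T:A} from a structure theorem. A \emph{stacky
modification} is a proper morphism with finite diagonal that is an isomorphism
over a dense open substack of the target. Its (relative, geometric) stabilizers
are finite group schemes, possibly non-reduced. It is \emph{tame} if they are
linearly reductive.

\begin{theoremalpha}[Functorial factorization]\label{T:B}
Let $\pi\colon X\to S$ be a stacky modification of a noetherian algebraic stack,
and let $U\subseteq S$ be the maximal open substack over which $\pi$ is an
isomorphism. Then there are a sequence of blow-ups and root stacks
$\widetilde{X}\to X$, a stacky blow-up sequence $\widetilde{S}\to S$, both with
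centers over $S\smallsetminus U$, and an $S$-isomorphism
$\widetilde{X}\cong\widetilde{S}$. These are functorial for flat morphisms
$S'\to S$ of noetherian stacks. Furthermore:
\begin{enumerate}
\item The order of each root stack in $\widetilde{X}\to X$ is invertible along
  its center. Thus $\widetilde{S}\to S$ is Deligne--Mumford if $\pi$ is.
\item If $S$ is defined over a field, or if $\pi$ is tame, then
  $\widetilde{X}\to X$ consists of ordinary blow-ups.
\item If $\pi$ is tame, then no Artin--Schreier stacks occur.
\end{enumerate}
\end{theoremalpha}

Finding an explicit cofinal class of stacky modifications is the first goal set
out in~\cite{Ryd-wild}. Theorem~\ref{T:B} provides one over every noetherian
base. The functorial statement was known for $S$ smooth in characteristic
zero~\cite[Thm.~3.2]{Ryd-flat}. For wild stabilizers in mixed characteristic, we
know of no earlier published version, functorial or not.

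\subsection*{Applications}
Rational maps to proper stacks with finite diagonal are resolved by functorial
stacky blow-up sequences, with no tameness assumption
(Theorem~\ref{T:indeterminacy}). Also, a stack with finite inertia and
generically trivial stabilizers can, after a canonical modification, be rebuilt
from its coarse space by a stacky blow-up sequence (Theorem~\ref{T:coarse}).

\subsection*{On the proofs}
Theorem~\ref{T:B} is proved by descending induction on the maximal order $n$ of
a stabilizer. Functorial flatification lets us keep $\pi$ flat throughout. The
locus $Z\subseteq X$ where the order is $n$ is cut out by a Fitting ideal of the
inertia. One round of the algorithm has three steps.
\begin{enumerate}
\item Blow up $Z$.
\item Make the exceptional divisor descend to the base. A root stack of order
  $n$ does this.
\item Make the functions on the exceptional divisor descend to the base. The
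  obstruction lies in $R^1\pi_*\sO_X$, and we kill it with Artin--Schreier
  stacks.
\end{enumerate}
Afterwards all stabilizers have order less than $n$ (Lemma~\ref{L:drop}). For a
finite group action the reason is as follows. The ideal of $Z$ is generated by
the differences $\gamma b-b$. If it becomes principal with an invariant
generator $\tau$, and every $b$ becomes $b_0+\tau b'$ with $b_0$ invariant, then
the differences $\gamma b'-b'$ generate the unit ideal. So no fixed point
remains.

The difficulty is to do (iii) canonically. We never choose an Artin--Schreier
equation or a quotient of an inertia group. Instead we attach a stack to a whole
Frobenius-stable submodule of $R^1\pi_*\sO_X$. In mixed characteristic,
Frobenius is only defined on classes with poles that are small compared with
$p$. An a priori bound on the number of iterations needed
(Lemma~\ref{L:additive}) lets us cut every class into pieces that are small
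enough.

For Theorem~\ref{T:A}, we apply Theorem~\ref{T:B} to the closure of $U$ in the
\'etale part of the Hilbert stack of $X/S$.

Blowing up the locus of maximal stabilizers is a familiar idea,
see~\cite{Kir,RY,BR}. Artin--Schreier stacks originate in work of Kresch and
Rydh, and were developed for curves by Kobin~\cite{Kob}. The two flatifications
at the end of the proof of Theorem~\ref{T:A} are taken
from~\cite[\S2]{Ryd-flat}.

\subsection*{Remarks}

\subsubsection*{Artin--Schreier stacks}
Our definition allows arbitrary rank and infinitesimal stabilizers such as
$\alpha_p$, just as root stacks allow $\mu_p$. We do not claim that it agrees
with the one in Rydh's work. In Theorem~\ref{T:A}(ii) the composite $g$ is
Deligne--Mumford, but its individual steps need not be. We do not know whether
that can be arranged.

\subsubsection*{Smoothness}
The algorithm does not preserve smoothness of the base. In particular,
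Theorem~\ref{T:A} does not recover the smooth centers
of~\cite[Thm.~C]{Ryd-flat}.

\section{Artin--Schreier stacks}\label{S:AS}

Let $S$ be a noetherian algebraic stack and $E$ an effective Cartier divisor on
$S$, with local equation $t$. An $S$-stack $T$ is \emph{$E$-regular} if the
inverse image of $E$ is an effective Cartier divisor, which we then also denote
by $E$. Flat $S$-stacks and blow-ups of $S$ are $E$-regular. For such $T$ put
\[
K_T=\varinjlim_k \sO_T(kE)/\sO_T .
\]
Locally this is $\sO_T[1/t]/\sO_T$. It is the pull-back of $K_S$, and
multiplication by any factor of $t$ is surjective on it. For a quasi-coherent
module $M$, we write $M[E]$ for the submodule killed by the ideal of $E$.

Let $p$ be a prime and suppose that $p=0$ on $pE$, that is, $t^p\mid p$. This is
automatic in characteristic $p$. Then $x\mapsto x^p$ induces a map
\[
F\colon K_T[E]\to K_T[pE],
\]
which locally is the $p$th power map $\sO_T/(t)\to\sO_T/(t^p)$. It is
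\emph{$p$-linear}: it is additive and $F(cx)=c^pF(x)$.

\begin{definition}
An \emph{Artin--Schreier datum} along $E$ is an extension of quasi-coherent
modules
\[
0\to K_S\to M\to N\to 0
\]
together with a $p$-linear map $F\colon M[E]\to M[pE]$ that extends $F$ on
$K_S[E]$. We require $N$ to be \emph{diagonal}: smooth-locally on $S$, it is
isomorphic to $\bigoplus_{i=1}^r\sO_S/(s_i)$ for some $s_i$ dividing $t$.
\end{definition}

Since $K_S$ is divisible by the $s_i$, the extension splits locally. Its
pull-back $M_T$ to an $E$-regular stack $T$ is therefore an extension of $N_T$
by $K_T$, the module $M_T[E]$ is the pull-back of $M[E]$, and $F$ extends to it
by $p$-linearity. A \emph{solution} of the datum over $T$ is an $\sO_T$-linear
retraction $\rho\colon M_T\to K_T$ such that $\rho F=F\rho$ on $M_T[E]$.

\begin{proposition}\label{P:AS}
For every Artin--Schreier datum $M$ along $E$, there is a flat stacky
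modification $S(M)\to S$ such that, for $E$-regular $T$, the groupoid of
$S$-morphisms $T\to S(M)$ is naturally equivalent to the set of solutions over
$T$. It is an isomorphism outside $E$, its formation commutes with flat base
change, and its stabilizers are finite subgroup schemes of powers of $\Ga$.
\end{proposition}
\begin{proof}
Solutions form a sheaf in the smooth topology. A flat $S$-stack is $E$-regular,
so the universal property determines $S(M)$ up to an equivalence that is unique
up to unique $2$-isomorphism. It also gives compatibility with flat base change.
By descent we may thus assume that $S=\Spec R$ and
$M=K_S\oplus\bigoplus_{i=1}^r R/(s_i)\,e_i$.

Write $F(e_i)=\kappa_i+\sum_j\alpha_{ij}e_j$ with $\kappa_i\in K_S$ and
$\alpha_{ij}\in R$. Since $s_i^pF(e_i)=F(s_ie_i)=0$, there are $a_i,b_{ij}\in R$
with $\kappa_i=a_i/s_i^p$ and $s_i^p\alpha_{ij}=b_{ij}s_j$. Put
\[
\Phi_i(w)=w_i^p-\sum_j b_{ij}w_j-a_i\in R[w_1,\dots,w_r].
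\]
A retraction over an affine $E$-regular scheme $T$ is given by
$\rho(e_i)=w_i/s_i$, where the function $w_i$ is determined modulo $s_i$. It is
a solution exactly when $s_i^p$ divides $\Phi_i(w)$ for all $i$.

Writing $sz=(s_iz_i)_i$, we have $\Phi_i(w+sz)-\Phi_i(w)=s_i^p\Psi_i(w,z)$,
where
\[
\Psi_i(w,z)=z_i^p-\sum_j\alpha_{ij}z_j
 +\frac{p}{s_i^p}\sum_{0<k<p}\frac1p\binom pk w_i^{p-k}(s_iz_i)^k .
\]
Let $Y=\Spec R[w,y]/(\Phi_i(w)-s_i^py_i)_i$. As the $s_i$ are non-zero-divisors
in $R$, the formula
\[
z\cdot(w,y)=\bigl(w+sz,\ y+\Psi(w,z)\bigr)
\]
defines an action of $\Ga^r$ on $Y$. Set $S(M)=[Y/\Ga^r]$. For $T$ as above,
every $\Ga^r$-torsor on $T$ is trivial, $Y(T)$ is the set of $w$ with
$s_i^p\mid\Phi_i(w)$, and $\Ga^r(T)$ acts freely on it. This gives the universal
property. Outside $E$ the action is simply transitive, so $S(M)\to S$ is an
isomorphism there.

Let $P=\Spec R[w]/(\Phi_i)_i\subseteq Y$ be the locus $y=0$. The pull-back of
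$P\to S(M)$ to $Y$ is given by the equations $y_i+\Psi_i(w,z)=0$ in the
variables $z$. Both this system and the system $\Phi_i=0$ express the $p$th
power of each variable as a polynomial of total degree less than $p$. Hence
$P\to S(M)$ and $P\to S$ are finite and flat of degree $p^r$. It follows that
$S(M)\to S$ is flat and universally closed. Its diagonal is finite because
$P\times_{S(M)}P\to P\times_SP$ is a morphism of finite $S$-schemes.
\end{proof}

We call $S(M)\to S$ an \emph{Artin--Schreier stack} with center $E$.

\begin{example}
In characteristic $p$, the polynomials $\Psi_i=z_i^p-\sum_j\alpha_{ij}z_j$
define a finite flat subgroup scheme $G\subseteq\Ga^r$, and $S(M)=[P/G]$. If
$(\alpha_{ij})$ is invertible, then $G$ is \'etale. For $r=1$ and $\alpha=1$ we
get the example of the introduction. Over this stack, the $\ZZ/p\ZZ$-torsor
$x^p-x=a/s^p$ extends across $s=0$.
\end{example}

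The following standard fact produces diagonal modules.

\begin{lemma}\label{L:diagonal}
Let $N$ be a coherent $\sO_S$-module killed by $t$. If all Fitting ideals of $N$
are invertible, then $N$ is diagonal.
\end{lemma}
\begin{proof}
We may work over a local ring. Choose a presentation matrix with $r$ rows. Its
ideals of minors $I_1,\dots,I_r$ are invertible, so some entry $s_1$ generates
$I_1$. Row and column operations bring the matrix to block diagonal form with
blocks $s_1$ and $A$, where $s_1$ divides all entries of $A$. Then
$I_{k+1}=s_1I_k(A)$, and we conclude by induction on $r$. The diagonal entries
divide $t$ because $t$ kills $N$.
\end{proof}

Each step of a stacky blow-up sequence has a center, and such sequences can be
pulled back along flat morphisms. A construction of sequences is
\emph{functorial} if it commutes with flat base change of noetherian stacks,
after steps with empty center have been deleted.

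\section{Functorial factorization}\label{S:factorization}

In this section we prove Theorem~\ref{T:B}. A morphism of stacks is \'etale if
it is flat and locally of finite presentation with \'etale diagonal. We use the
following standard facts.

A proper \'etale morphism is, locally on the base, a product with a finite
groupoid. Indeed, it is a gerbe with finite \'etale inertia over a finite
\'etale cover. In particular, a stacky modification is an isomorphism over every
open substack over which it is \'etale.

The fibers of a flat stacky modification have dimension zero, since its generic
fibers do. Its geometric fibers are thus finite and discrete as topological
spaces. If it is also representable, then it is finite and flat of degree one,
hence an isomorphism.

Finally, higher direct images of coherent sheaves under proper morphisms of
noetherian stacks are coherent~\cite[Thm.~1.2]{Ols} and commute with flat base
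change.

\subsection{Preparation}
The main result that we take from~\cite{Ryd-flat} is the following.

\begin{theorem}[{\cite[Thm.~1.1]{Ryd-flat}}]\label{T:flat}
Let $f\colon X\to S$ be a proper morphism of noetherian algebraic stacks and $V$
the maximal open substack of $S$ over which $f$ is flat. There is a functorial
sequence of blow-ups $S'\to S$, with centers over $S\smallsetminus V$, for which
the strict transform $X'$ is flat over $S'$. Here $X'$ is a closed substack of
$X\times_SS'$ that agrees with $X$ over $V$.
\end{theorem}

Suppose that $f$ is flat outside an effective Cartier divisor $D$ on $S$ and
that $X$ is $D$-regular. Then $X'\to X$ is the sequence of blow-ups in the
inverse images of the centers. Indeed, both stacks are $D$-regular and closed in
$X\times_SS'$, so both are the schematic closure of the complement of $D$. In
this situation, to \emph{flatify} $f$ means to replace it with $X'\to S'$.

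\begin{lemma}\label{L:prepare}
Let $f\colon X\to S$ be a proper morphism with finite diagonal of noetherian
stacks, and $U$ the maximal open substack over which it is \'etale. There is a
functorial sequence of blow-ups $S'\to S$, with centers over
$S\smallsetminus U$, such that $U$ is the complement of an effective Cartier
divisor in $S'$, and such that blowing up the inverse images of the centers in
$X$ gives a stack $X'$ that is flat over $S'$.
\end{lemma}
\begin{proof}
Let $X_1\to S_1$ be given by Theorem~\ref{T:flat}, let $\Delta$ be its diagonal
and put $\sB=\Delta_*\sO_{X_1}$. Consider the ideal of $X_1$ in $X\times_SS_1$,
the sheaf $\Omega_\Delta$, and the sheaf
$\coker(\sB^\vee\otimes\sB\to\sEnd\,\sB)$. The last two vanish exactly where
$\Delta$ is unramified and flat, respectively.

Each of the three is a coherent sheaf $\sG$ on a proper $S_1$-stack
$e\colon T\to S_1$. Its annihilator $\ker(\sO_{S_1}\to e_*\sEnd\,\sG)$ commutes
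with flat base change. Let $J$ be the product of the three annihilators and of
the ideals of the exceptional divisors of $S_1\to S$. Then $J$ is the unit ideal
over $U$. Conversely, the complement of $V(J)$ is an open substack of $S$ over
which $X$ equals $X_1$ and is \'etale. So this complement is $U$.

Let $S'$ be the blow-up of $J$. Both $X'$ and the flat $S'$-stack
$X_1\times_{S_1}S'$ are the schematic closure of $f^{-1}(U)$ in $X\times_SS'$.
\end{proof}

We call a stacky modification $\pi\colon X\to S$ \emph{prepared} if it is flat
and is an isomorphism outside a given effective Cartier divisor $D$. None of our
constructions will depend on $D$. A \emph{transformation} of a prepared $\pi$ is
a finite sequence of the following moves, with centers lying over $|D|$.
\begin{itemize}
\item[(a)] Pull $\pi$ back along a blow-up or a root stack of $S$. As $\pi$ is
  flat, this performs an operation of the same kind on $X$.
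\item[(b)] Blow up $X$ and then flatify.
\item[(c)] Replace $\pi$ with a lift $X\to S'$ to a root stack or
  Artin--Schreier stack $S'\to S$, and then flatify.
\end{itemize}
The lift in (c) is a stacky modification because $S'\to S$ has finite diagonal.
In (b) and (c), the flatification only has centers over the image in $S$ of the
center of the move.

The outcome is a prepared $\pi'\colon X'\to S'$, a stacky blow-up sequence
$g\colon S'\to S$, and a sequence of blow-ups and root stacks $h\colon X'\to X$.
The morphism $X'\to X\times_SS'$ is representable, since this holds for each
move. Hence \emph{the stabilizers of $\pi'$ are subgroup schemes of those of
$\pi$}. In particular, tameness is preserved~\cite[\S2]{AOV}.

We write $H=R^1\pi_*\sO_X$ and $H'=R^1\pi'_*\sO_{X'}$. The transformation
\emph{kills} a submodule $H_0\subseteq H$ if the natural map $g^*H_0\to H'$ is
zero.

\subsection{Local covers}
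A \emph{test ring} for $S$ is a complete noetherian local ring $A$ with
algebraically closed residue field, together with a flat morphism
$\Spec A\to S$. Every point of $S$ is the image of the closed point of a test
ring \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. The second part of the next lemma
is the usual slicing argument, cf.~\cite{KM}, with control of the degree.

\begin{lemma}\label{L:cover}
Let $\pi\colon X\to S$ be prepared.
\begin{enumerate}
\item We have $\pi_*\sO_X=\sO_S$.
\item If $S=\Spec A$ for a test ring $A$, then the closed fiber has a single
  point $x$. There is a finite flat morphism $P=\Spec B\to X$, with $B$ local,
  whose degree is the order $d$ of the stabilizer of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Locally on $S$, a function on $X$ has the form $a/s^k$, where $a$ is a
function on $S$ and $s$ is an equation of $D$. Since $\pi$ is faithfully flat,
$s^k$ already divides $a$ on $S$.

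(ii) Let $k$ be the residue field and let $x$ be a $k$-point of the closed
fiber, with stabilizer $G$. Then $BG\to X$ is a closed immersion whose image is
open in the closed fiber. Choose a smooth presentation $W\to X$. The scheme
$W_0=W\times_XBG$ is smooth over $k$, because $BG$ is. Choose a closed point
$w\in W_0$ and lift a regular system of parameters of $W_0$ at $w$ to functions
on $W$ near $w$. Let $W'$ be their zero scheme.

The fiber $W\times_X\Spec k$ is a $G$-torsor over $W_0$, so these functions form
a regular sequence on it above $w$. Hence $W'\to X$ is flat at $w$
\cite[IV, 11.3.8]{EGA}. Moreover $w$ is isolated in the closed fiber of
$W'\to S$. As $A$ is henselian, $B=\sO_{W',w}$ is finite over $A$. The flat
morphism $P\to X$ is then finite, since $\pi$ has finite diagonal. Its degree at
$x$ is $d$, since $P\times_XBG=\Spec k$. By (i), $X$ is connected, so $P\to X$
has degree $d$ everywhere. In particular it is surjective, and $x$ is the only
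point of the closed fiber.
\end{proof}

\begin{lemma}\label{L:norm}
Let $\pi\colon X\to S$ be prepared.
\begin{enumerate}
\item If all stabilizers have order at most $n$, then $n!\,H=0$. If $\pi$ is
  tame, then $H=0$.
\item Let $C$ be an effective Cartier divisor on $X$ along which the orders of
  the stabilizers divide $n$. Then $nC=\pi^{-1}(E_0)$ for a unique effective
  Cartier divisor $E_0$ on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (ii), the only candidate for the ideal of $E_0$ is $\pi_*\sO_X(-nC)$. So both
statements can be checked over test rings, where we have the cover $P\to X$ of
degree $d$.

(i) Since $H^1(P,\sO_P)=0$, the trace shows that $dH=0$. If $\pi$ is tame, then
push-forward of quasi-coherent sheaves to the coarse space is
exact~\cite[Thm.~3.2]{AOV}. The coarse space is finite over $A$, so $H=0$.

(ii) If $x\notin C$, then $C$ is empty. Otherwise $d$ divides $n$. As $B$ is
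local, the inverse image of $C$ in $P$ has an equation $b\in B$. Its norm lies
in $\Gamma(X,\sO_X)=A$ and is an equation of $dC$. The $(n/d)$th power of the
norm defines $E_0$.
\end{proof}

\subsection{Killing cohomology}
Throughout this subsection, $n\geq2$ is fixed and $\pi\colon X\to S$ is prepared
with stabilizers of order at most $n$. We let $E$ be an effective Cartier
divisor on $S$ with $|E|\subseteq|D|$, and form $K_S$ and $K_X$ with respect to
$E$. The sequences $0\to\sO_X\to\sO_X(kE)\to K_X[kE]\to0$ and
Lemma~\ref{L:cover}(i) give an exact sequence
\begin{equation}\label{E:connecting}
0\to K_S\to\pi_*K_X\to H,
\end{equation}
in which the coherent module $M_0=\pi_*K_X[E]$ maps onto $H[E]$.

Let $p$ be a prime and put $q=p^{n-1}$. If $p=0$ on $qE$, then $F$ is defined on
$K_X[(q/p)E]$, so the iterates $F,\dots,F^{n-1}$ are defined on $M_0$. Let
$M_i\subseteq\pi_*K_X$ be the submodule generated by $F^i(M_0)$. By
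$p$-linearity it is generated by the images of local generators of $M_0$. Thus
it is coherent and commutes with flat base change.

\begin{lemma}\label{L:additive}
If $p=0$ on $qE$, then $M_{n-1}\subseteq K_S+M_0+\dots+M_{n-2}$.
\end{lemma}
\begin{proof}
We may assume that $S=\Spec A$ for a test ring $A$. Let $u$ be an equation of
$E$, let $P=\Spec B\to X$ be the cover of degree $d\leq n$, and put $Q=p^{d-1}$.

We first construct a universal additive polynomial, in the manner of
Ore~\cite{Ore}. In $\FF_p[\xi_1,\dots,\xi_d]$, let $\Lambda$ be the $\FF_p$-span
of the differences $\xi_j-\xi_k$. It is a group of order $Q$, so
\[
L(T)=\prod_{\lambda\in\Lambda}(T-\lambda)=T^Q+\sum_{i<d-1}c_iT^{p^i}
\]
is additive. The coefficient $c_i$ is symmetric, homogeneous of degree $Q-p^i$,
and invariant under simultaneous translation of the $\xi_j$. The value
$c=L(\xi_j)$ is independent of $j$, hence also symmetric. It follows that
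$\prod_j(T-\xi_j)$ divides $L(T)-c$ over the ring of symmetric polynomials.

Now let $x\in M_0$ and write its pull-back to $P$ as $w/u$ with $w\in B$. The
characteristic polynomial of $w$ for the finite flat morphism $P\to X$ has
coefficients in $\Gamma(X,\sO_X)=A$. Since $A/(u^Q)$ is an $\FF_p$-algebra, we
can evaluate the symmetric polynomials $c_i$ and $c$ on it, which gives elements
$c_i(w),c(w)\in A/(u^Q)$. By the Cayley--Hamilton theorem,
\begin{equation}\label{E:CH}
w^Q+\sum_{i<d-1}c_i(w)w^{p^i}=c(w)\quad\text{in }B/(u^Q).
\end{equation}

Over a smooth affine chart $V\to X$ we can write $x=w_0/u$ for a function $w_0$
on $V$. Then $w=w_0+uz$ for a function $z$ on $P\times_XV$. Translation
invariance and homogeneity give $c_i(w)=u^{Q-p^i}c_i(z)$ in $\sO_V/(u^Q)$. As
$\pi$ is faithfully flat, it follows that $c_i(w)=u^{Q-p^i}\gamma_i$ for some
$\gamma_i\in A$. Dividing \eqref{E:CH} by $u^Q$ yields
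\[
F^{d-1}x+\sum_{i<d-1}\gamma_iF^ix=c(w)/u^Q\in K_S[QE].
\]
This holds on $P$, hence on $X$. Applying $F^{n-d}$ proves the lemma.
\end{proof}

\begin{lemma}\label{L:kill-small}
If $p=0$ on $qE$, then there is a transformation with centers over $E$,
functorial in $(\pi,E)$, that kills $H[E]$ and involves no root stacks.
\end{lemma}
\begin{proof}
Put $E'=(q/p)E$ and $M=K_S+M_0+\dots+M_{n-2}\subseteq\pi_*K_X$. Since $M_i$ is
killed by the ideal of $p^iE$, the quotient $N=M/K_S$ is a coherent
$\sO_{E'}$-module and
\[
M[E']=K_S[E']+M_0+\dots+M_{n-2}.
\]
By Lemma~\ref{L:additive}, $F$ maps $M[E']$ to $M[pE']$.

Let $S_1\to S$ be the blow-up of the product of the Fitting ideals of $N$, and
let $\pi_1\colon X_1\to S_1$ be the pull-back of $\pi$. The module $N_{S_1}$ is
diagonal by Lemma~\ref{L:diagonal}. The composite
\[
K_{S_1}\to M_{S_1}\to\pi_{1*}K_{X_1}
\]
is injective because $\pi_1$ is faithfully flat. So $M_{S_1}$ is an extension of
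$N_{S_1}$ by $K_{S_1}$. The natural map $(M[E'])_{S_1}\to M_{S_1}[E']$ is then a
map of extensions of $N_{S_1}$ by $K_{S_1}[E']$, hence an isomorphism. We can
therefore extend $F$ to $M_{S_1}[E']$ by $p$-linearity. This makes $M_{S_1}$ an
Artin--Schreier datum along $E'$.

The map $M_{S_1}\to\pi_{1*}K_{X_1}$ commutes with $F$, so it is adjoint to a
solution over $X_1$. By Proposition~\ref{P:AS} we get a lift
$\pi_2\colon X_1\to S_2=S_1(M_{S_1})$. If $x$ is a local section of $M_0$, then
the universal solution sends $x$ to a section of $K_{S_2}$ whose pull-back to
$X_1$ is $x$. Since the connecting map in \eqref{E:connecting} is natural, the
class of $x$ vanishes in $R^1\pi_{2*}\sO_{X_1}$. We finish by flatifying
$\pi_2$. Every step commutes with flat base change.
\end{proof}

\begin{proposition}\label{P:kill}
For arbitrary $E$, there is a transformation with centers over $E$, functorial
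in $(\pi,E)$, that kills $H[E]$. The order of each of its root stacks is
invertible along the center, and there are none if $S$ is defined over a field.
If $\pi$ is tame, then all its centers are empty.
\end{proposition}
\begin{proof}
For a prime $p$, let $H[E,p]$ be the kernel of $p$ on $H[E]$. It is enough to
kill $H[E,p]$. Indeed, write $n!=p_1\cdots p_k$ with primes
$p_1\leq\dots\leq p_k$, and treat these one after the other. By
Lemma~\ref{L:norm}(i) and induction, the image of the original $H[E]$ after $j$
stages is annihilated by $p_{j+1}\cdots p_k$.

Let $J$ be the annihilator of $H[E,p]$. It contains $p$ and the ideal of $E$.
Put $m=q+1$, which is prime to $p$. We make four moves of type (a). The letters
$t,v,e,\epsilon,u$ below are local equations of globally defined divisors.
\begin{enumerate}
\item Blow up $J$, so that $J=(t)$ and $t\mid p$.
\item Blow up $(t^m,p)$, so that $(t^m,p)=(v)$. Write $t^m=ve$.
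\item Take the $m$th root stack along $e=0$, so that $e=\epsilon^m$.
\item Blow up $(t,\epsilon)$.
\end{enumerate}
All centers lie over $V(J)$, where $m$ is invertible.

The ideal $(t,\epsilon)$ is now generated by $\epsilon$. For if $t$ generates it
at a point, say $\epsilon=ct$, then $vc^m=1$ and $c$ is a unit. So
$u=t/\epsilon$ defines an effective Cartier divisor $E_1$, and $u^m=v$. Since
$v\mid p$, we have $p=0$ on $qE_1$. Since $t$ divides both $t^m$ and $p$, it
divides $u^m$. Hence $u^m$ annihilates the image of $H[E,p]$.

Now apply Lemma~\ref{L:kill-small} $m$ times, each time to the pull-back of
$E_1$. If a class $\eta$ is annihilated by $u^j$, then one application kills
$u^{j-1}\eta$. So after $m$ applications $H[E,p]$ has been killed.

If $H[E,p]=0$, then $t$ is a unit and all centers are empty. This is the case if
$\pi$ is tame or $p$ is invertible on $S$. If $p=0$ on $S$, then $e$ is a unit,
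so the root stack has empty center.
\end{proof}

\subsection{Reduction of stabilizers}
Let $\pi\colon X\to S$ be prepared with stabilizers of order at most $n$, where
$n\geq2$. The inertia $I_{X/S}$ is the spectrum of a coherent $\sO_X$-algebra.
Let $Z\subseteq X$ be the closed substack defined by the $(n-1)$th Fitting ideal
of this module. Its points are those with stabilizer of order $n$, and its
formation commutes with base change.

\begin{lemma}\label{L:drop}
Let $\pi'\colon X'\to S'$ be obtained from $\pi$ by a transformation, with
morphisms $g\colon S'\to S$ and $h\colon X'\to X$. Put $Z'=h^{-1}(Z)$. Suppose
that
\begin{enumerate}
\item $Z'=\pi'^{-1}(E)$ for an effective Cartier divisor $E$ on $S'$, and
\item the image of $g^*\pi_*\sO_Z\to\pi'_*\sO_{Z'}$ is contained in $\sO_E$.
\end{enumerate}
Then all stabilizers of $\pi'$ have order less than $n$.
\end{lemma}
\begin{proof}
Suppose that a geometric point $x'$ of $X'$ has a stabilizer $G'$ of order $n$.
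Then so does $h(x')$. Conditions (i) and (ii), and the representability of
$X'\to X\times_SS'$, persist under flat base change on $S$ and on $S'$. We may
thus assume that $S$ is the spectrum of a test ring, that $x'$ lies over its
closed point, that $S'$ is an affine scheme, and that $E$ has an equation
$\tau$. Then $h$ is representable.

Let $P=\Spec B\to X$ be the cover of Lemma~\ref{L:cover}, which has degree $n$.
Write $P\times_XP=\Spec C$, let $\sigma_0,\sigma_1\colon B\to C$ be the two
structure maps, and put $\delta=\sigma_1-\sigma_0$. Through $\sigma_0$, the ring
$C$ is a free $B$-module of rank $n$. Fix a basis. The pull-back of the inertia
to $P$ is the spectrum of $C/\delta(B)C$. By the definition of Fitting ideals,
the ideal $\mathfrak b\subseteq B$ of $Z\times_XP$ is the smallest ideal with
$\delta(B)C\subseteq\mathfrak bC$. It is therefore generated by the coordinates
of the elements $\delta(b)$ for $b\in B$.

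Let $b\in B$. Since $\delta(b)\in\mathfrak bC$, the class of $b$ modulo
$\mathfrak b$ descends to a function on $Z$. By (ii), the pull-back of this
function to $Z'$ comes from a function $b_0$ on $S'$. On the algebraic space
$P'=P\times_XX'$ we have $\mathfrak b\sO_{P'}=(\tau)$ by (i), and $\tau$ is a
non-zero-divisor. So $b=b_0+\tau b'$ for a function $b'$ on $P'$. As $b_0$ and
$\tau$ come from $S'$, we obtain
\[
\delta(b)=\tau\,\delta(b')\quad\text{on}\quad
R'=P'\times_{X'}P'=P'\times_P\Spec C .
\]

Lift $x'$ to a geometric point $y$ of $P'$. The fiber $R'_y$ of the first
projection has length $n$. It contains $G'$ as the closed subscheme on which the
two projections agree. Hence $R'_y=G'$, and $\delta(b')$ vanishes on $R'_y$.
This means that the coordinates of $\delta(b')$ lie in the maximal ideal
$\mathfrak m_y$ of the strict local ring of $P'$ at $y$. As $b$ was arbitrary,
we get $(\tau)\subseteq\tau\mathfrak m_y$ in this ring. This is impossible for a
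non-zero-divisor $\tau$.
\end{proof}

\subsection{Proof of the factorization theorem}

\begin{proof}[Proof of Theorem~\ref{T:B}]
By Lemma~\ref{L:prepare} we may assume that $\pi$ is prepared, with $U$ the
complement of $D$. Choose a bound $n_0$ for the orders of the stabilizers. For
$n=n_0,n_0-1,\dots,2$ we carry out the following round, at the start of which
all stabilizers have order at most $n$.

\emph{Step 1.} Blow up $Z\subseteq X$ and flatify. This gives
$\pi_1\colon X_1\to S_1$, and the inverse image of $Z$ in $X_1$ is an effective
Cartier divisor $Z_1$.

\emph{Step 2.} The stabilizers of $\pi_1$ along $Z_1$ are subgroup schemes of
group schemes of order $n$, so their orders divide $n$. By
Lemma~\ref{L:norm}(ii), $nZ_1=\pi_1^{-1}(E_0)$ for a unique divisor $E_0$. Thus
$Z_1$ defines a lift of $\pi_1$ to the $n$th root stack of $S_1$ along $E_0$.
Flatify this lift to get $\pi_2\colon X_2\to S_2$. If $E$ denotes the pull-back
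to $S_2$ of the root of $E_0$, then the inverse image $Z_2$ of $Z$ equals
$\pi_2^{-1}(E)$.

\emph{Step 3.} Apply Proposition~\ref{P:kill} to $\pi_2$ and $E$, to get
$\pi_3\colon X_3\to S_3$. Let $Z_3=\pi_3^{-1}(E)$.

We claim that all stabilizers of $\pi_3$ have order less than $n$. For $i=2,3$,
put $H_i=R^1\pi_{i*}\sO_{X_i}$. The sequence
$0\to\sO_{X_i}(-E)\to\sO_{X_i}\to\sO_{Z_i}\to0$ gives a natural exact sequence
\[
0\to\sO_E\to\pi_{i*}\sO_{Z_i}\to H_i[E]\otimes\sO_{S_i}(-E)\to0 .
\]
Step 3 kills $H_2[E]$, so every local section of $\pi_{2*}\sO_{Z_2}$ pulls back
to a section of $\sO_E$ on $S_3$. This applies in particular to sections that
come from $\pi_*\sO_Z$. The claim now follows from Lemma~\ref{L:drop}.

After the last round we have a flat stacky modification
$\widetilde X\to\widetilde S$ with trivial stabilizers. It is representable,
hence an isomorphism.

For fixed $n$, each step commutes with flat base change. All centers of round
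$n$ lie over $\pi(Z)$, so they are empty if no stabilizer has order $n$. Up to
steps with empty center, the result is therefore independent of $n_0$, and it is
functorial.

The source only undergoes root constructions in Step 3, and Artin--Schreier
stacks only occur in Step 3. So (i)--(iii) follow from
Proposition~\ref{P:kill}.
\end{proof}

\section{Functorial \'etalification}\label{S:etalification}

Let $f\colon X\to S$ be a proper morphism with finite diagonal of noetherian
stacks. For an $S$-scheme $T$, let $\sH(T)$ be the groupoid of finite morphisms
$W\to X\times_ST$ such that $W\to T$ is \'etale. This defines a stack $\sH$ over
$S$, the \'etale part of the Hilbert stack of~\cite{HR}. We prove directly what
we need about it.

Since $W\to T$ is proper and \'etale, it is locally of the form
$\Gamma\times T$ for a finite groupoid $\Gamma$. Hence $\sH$ is the disjoint
union of substacks $\sH_\Gamma$, indexed by the equivalence classes of finite
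groupoids. If $\Gamma$ is a set with $d$ elements, then $\sH_\Gamma$ is the
stack quotient of the $d$th fiber power of $X/S$ by the symmetric group.

\begin{lemma}\label{L:Hilb}
If $f$ is Deligne--Mumford or $\Gamma$ is a set, then $\sH_\Gamma$ is algebraic
and proper over $S$ with finite diagonal. In the first case it is
Deligne--Mumford over $S$.
\end{lemma}
\begin{proof}
We may assume that $S$ is affine. Let $Q_\Gamma$ be the stack whose $T$-points
are the representable $T$-morphisms $\Gamma\times T\to X\times_ST$. If
$\Gamma=\coprod_iBG_i$, then $Q_\Gamma$ is the fiber product over $S$ of the
$Q_{BG_i}$.

The stack $Q_{BG}$ classifies a point of $X$ together with a monomorphism from
$G$ to its automorphism group. If $G$ is trivial, then $Q_{BG}=X$. In general,
the homomorphisms $G\to I_{X/S}$ form a closed substack of a fiber power of the
inertia, which is finite over $X$. If $f$ is Deligne--Mumford, then the unit
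section of the inertia is open and closed, so injectivity is an open and closed
condition. In both cases $Q_\Gamma\to S$ is proper with finite diagonal, and it
is Deligne--Mumford if $f$ is.

A representable morphism $\Gamma\times T\to X\times_ST$ is proper and
quasi-finite, hence finite. This gives a morphism $Q_\Gamma\to\sH_\Gamma$. Its
fiber over $W\in\sH_\Gamma(T)$ is the stack of equivalences
$\Gamma\times T\to W$. Locally on $T$, this is the finite groupoid of
self-equivalences of $\Gamma$. So $Q_\Gamma\to\sH_\Gamma$ is proper, \'etale and
surjective. A smooth presentation of $Q_\Gamma$ is therefore also one of
$\sH_\Gamma$. It follows that $\sH_\Gamma$ is algebraic, of finite type and
universally closed over $S$.

The diagonal of $\sH_\Gamma$ pulls back to the representable morphism
$Q_\Gamma\times_{\sH_\Gamma}Q_\Gamma\to Q_\Gamma\times_SQ_\Gamma$. Over
$Q_\Gamma$, its source is proper and \'etale, and its target has finite
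diagonal. So it is finite. It is also unramified if $Q_\Gamma$ is
Deligne--Mumford.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:A}]
By Lemma~\ref{L:prepare} we may assume that $f$ is flat and that $U$ is the
complement of an effective Cartier divisor $D$.

The identity of $f^{-1}(U)$ defines a section $U\to\sH|_U$, which is an open and
closed immersion. Indeed, for $T$ over $U$, every object $W\to X\times_ST$ of
$\sH(T)$ is finite and \'etale. As $X\times_ST\to T$ is open and closed, having
degree one is an open and closed condition on $T$.

The section meets only finitely many $\sH_\Gamma$, and by the hypothesis on $f$,
Lemma~\ref{L:Hilb} applies to each of them. Let $Y$ be the schematic closure of
$U$ in their union. Then $Y\to S$ is a stacky modification and an isomorphism
over $U$. Its formation commutes with flat base change.

Theorem~\ref{T:B} gives a functorial stacky blow-up sequence $S_1\to S$ and an
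$S$-morphism $S_1\to Y$. Since $f$ is flat, $X_1=X\times_SS_1\to X$ is also a
stacky blow-up sequence. The morphism $S_1\to\sH$ gives a finite morphism
$W\to X_1$, which is an isomorphism over $U$, with $W$ \'etale over $S_1$. Both
$W$ and $X_1$ are $D$-regular.

We conclude as in~\cite[\S2]{Ryd-flat}. First flatify $W\to X_1$. This turns it
into an isomorphism, so we get a sequence of blow-ups $X_2\to X_1$ that factors
through $W$. Then flatify $X_2\to S_1$. This gives sequences of blow-ups
$\widetilde S\to S_1$ and $\widetilde X\to X_2$ with $\widetilde X$ flat over
$\widetilde S$. The induced morphism
\[
\widetilde X\to W\times_{S_1}\widetilde S
\]
is a representable stacky modification. It is flat because its target is \'etale
over $\widetilde S$. So it is an isomorphism, and
$\widetilde X\to\widetilde S$ is \'etale.

Every step is functorial and has its center over $D$. In characteristic zero,
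$Y\to S$ is tame. If $f$ is Deligne--Mumford, then so is $Y\to S$. Thus (i) and
the assertion about $g$ in (ii) follow from Theorem~\ref{T:B}. Finally, $h$ is
Deligne--Mumford as soon as $fh=g\widetilde f$ is.
\end{proof}

\begin{example}[The hypothesis on $f$ is needed]\label{E:counter}
Let $k$ be algebraically closed of characteristic $p$ and let $R=k[[s]]$.
Consider the isogeny $\psi(w)=w^p-s^{p-1}w$ of $\Ga$ over $R$, and the induced
morphism $f\colon X=B\Ga\to S=B\Ga$. It is a gerbe banded by the finite flat
group scheme $\ker\psi$, so it is proper with finite diagonal. It is \'etale
over $U=\{s\neq0\}$. We claim that $f|_U$ does not extend to a proper \'etale
morphism $X'\to S'$ over any stacky modification $S'\to S$ that is an
isomorphism over $U$.

Suppose that it does. By the valuative criterion, the trivial torsor lifts to a
point $y\in S'(R')$ for some strictly henselian discrete valuation ring $R'$
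dominating $R$. This lifts further to a point $x\in X'(R')$. Consider the
morphisms of $R'$-schemes
\[
\Aut(x)\to\Aut(y)\to\mathbb G_{a,R'} .
\]
The first is finite and \'etale. The second is finite and an isomorphism on
generic fibers, so it has a section because $\mathbb G_{a,R'}$ is normal.
Pulling back along the section gives a finite \'etale cover of
$\mathbb G_{a,R'}$ with the same generic fiber as $\psi$. By normality, this
cover is $\psi$ itself. But $\psi$ is not \'etale.
\end{example}

\section{Applications of functorial factorization}\label{S:applications}

\subsection{Resolution of rational maps}
Resolving a rational map amounts to extending a rational section, so we state
the result in that form. The Nagata hypothesis below holds for stacks of finite
type over a field or over $\ZZ$.

\begin{theorem}\label{T:indeterminacy}
Let $S$ be a reduced noetherian algebraic stack that has a smooth presentation
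by a Nagata scheme. Let $Y\to S$ be proper with finite diagonal, and let
$\sigma$ be a section over a dense open substack $U\subseteq S$. Then there is a
stacky blow-up sequence $\widetilde S\to S$, with centers over
$S\smallsetminus U$, such that $\sigma$ extends to $\widetilde S\to Y$. It is
functorial for smooth morphisms $S'\to S$ of finite type. If $Y\to S$ is
Deligne--Mumford, then so is $\widetilde S\to S$. If $Y\to S$ has linearly
reductive stabilizers, then only blow-ups and root stacks occur.
\end{theorem}
\begin{proof}
Let $X$ be the normalization of $Y$ in $\sigma\colon U\to Y$. It is finite over
$Y$ \cite[Tag 03GR]{Stacks} and commutes with smooth base change
\cite[Tag 03GV]{Stacks}. Since $U\to Y|_U$ is finite, $X\to S$ is an isomorphism
over $U$. So it is a stacky modification whose stabilizers are subgroup schemes
of those of $Y\to S$. Now apply Theorem~\ref{T:B}.
\end{proof}

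For instance, a family of stable curves over $U$, or a torsor over $U$ under a
finite flat $S$-group scheme, extends over a canonical stacky blow-up sequence.
For $S$ smooth in characteristic zero, the theorem is
\cite[Thm.~3.3]{Ryd-flat}, whose reduction we have followed. For tame targets,
compare the valuative criterion of Bresciani and Vistoli~\cite{BV} and the work
of Jeon~\cite{Jeon}.

\subsection{Stacks and their coarse spaces}

\begin{theorem}\label{T:coarse}
Let $X$ be an algebraic stack with finite inertia, of finite type over a
noetherian scheme. Suppose that a dense open substack $U\subseteq X$ is an
algebraic space, and let $X\to S$ be the coarse moduli space. Then there is a
sequence of blow-ups and root stacks $\widetilde X\to X$, with centers outside
$U$, such that $\widetilde X\to S$ is a stacky blow-up sequence. Both sequences
are functorial for flat base change on $S$. Over a field, $\widetilde X\to X$
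consists of ordinary blow-ups. Every stabilizer of $\widetilde X$ is an iterated
extension of finite subgroup schemes of $\Gm$ and of powers of $\Ga$.
\end{theorem}
\begin{proof}
By the Keel--Mori theorem~\cite{KM}, $S$ is noetherian and $X\to S$ is a stacky
modification. Apply Theorem~\ref{T:B}. A stabilizer of $\widetilde X$ is
filtered by the kernels of its maps to the stabilizers of the intermediate
stacks in $\widetilde X\to S$. Each graded piece embeds in a stabilizer of the
corresponding step.
\end{proof}

The last assertion should be compared with the result of Abbes and Saito that a
generically free action of a finite group acquires stabilizers with normal Sylow
$p$-subgroups after a normalized blow-up~\cite[Prop.~2.22]{AS}. For smooth tame
stacks, the destackification theorem of Bergh and Rydh~\cite{BR} also describes
a modification of $X$ by root stacks, and it preserves smoothness.
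Theorem~\ref{T:coarse} gives no smoothness, but it applies to singular stacks
with arbitrary finite stabilizers.

\end{document}
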